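\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Vv}{\mathcal V}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Mm}{\mathcal M}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\title[Renormalization and dimension of bifurcation loci]{Renormalization and Hausdorff dimension of bifurcation loci for endomorphisms of $\P^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

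\begin{document}

\begin{abstract}
In every holomorphic family of endomorphisms of $\P^k$, the bifurcation locus and the supports of all powers of the bifurcation current have full Hausdorff dimension near each of their points. To prove this, we compare volume growth with the number of inverse branches, and extract from any bifurcation a sequence of renormalizations converging to a family $z^m+t$.
\end{abstract}

\maketitle

{\small\noindent\emph{Key Words}: holomorphic dynamics, bifurcation currents, Misiurewicz parameters, renormalization, Hausdorff dimension.}

\section{Introduction and results}

This paper determines the Hausdorff dimension of the bifurcation locus in an arbitrary holomorphic family of endomorphisms of $\P^k$. It extends to all dimensions the theorem that bifurcation loci of rational maps are as large as possible.

The one-dimensional result starts with Shishikura \cite{Sh}, who showed that the boundary of the Mandelbrot set has dimension $2$. Tan Lei \cite{TL} and McMullen \cite{McM} extended this to other families of rational maps. McMullen's proof covers all of them: it finds, near every bifurcation, a renormalization close to a unicritical family $q_t(z)=z^m+t$. The bifurcation locus is the support of a positive closed current \cite{DeM}, and Gauthier \cite{Ga} proved that, in the space of all rational maps of a given degree, the supports of its powers also have full dimension.

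For a family $(f_\lam)_{\lam\in M}$ of endomorphisms of $\P^k$, let $L(\lam)$ be the sum of the Lyapunov exponents of the equilibrium measure $\mu_\lam$, and let $J_\lam$ be the support of $\mu_\lam$. The \emph{bifurcation current} is $T:=dd^cL$ \cite{BB}. Berteloot, Bianchi and Dupont \cite{BBD} showed that its support, the \emph{bifurcation locus}, is where the dynamics on $J_\lam$ is unstable; see also \cite{Bi,BeBu,BJX}. The size of this set has been determined in particular situations. Berteloot and Bianchi \cite{BeBi} gave a lower bound for its dimension, which is maximal near isolated Latt\`es maps. Open sets of bifurcations were built near special maps in \cite{BT,Du1,Ta,Bie}, and inside the support of the bifurcation measure in \cite{GTV}. Astorg and Bianchi \cite{AB} obtained full dimension for the support of the bifurcation measure in families of polynomial skew products. Dujardin \cite{Du2} discusses these questions together with their analogue for H\'enon maps.

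Our main result needs no assumption on the family or on the parameter.

\begin{main}\label{A}
Let $(f_\lam)_{\lam\in M}$ be a holomorphic family of endomorphisms of $\P^k$ of degree $d\geq2$, and let $1\leq p\leq\dim M$. Every non-empty relatively open subset of $\Supp T^p$ has Hausdorff dimension $2\dim M$. Moreover, $\dim_HJ_\lam\geq2$ for all $\lam$ in a residual subset of $\Supp T^p$.
\end{main}

The case $p=1$ is that of the bifurcation locus. Product families show that this locus can have empty interior.

Theorem \ref{A} rests on an asymptotic version of McMullen's universality theorem. We denote by $\Mm_m$ the connectedness locus of $q_t(z)=z^m+t$.

\begin{main}\label{B}
Let $(f_\lam)$ be a family as above, parametrized by a disc, with $T\neq0$. There are an integer $m\geq2$, integers $N_n$, non-constant affine maps $t\mapsto\lam_n(t)$, and holomorphic maps
\[
\Phi_n(t,Z,W)\in\P^k,\qquad H_n(t,Z,W)\in\C\times\C^{k-1},
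\]
defined on polydiscs that exhaust $\C\times\C\times\C^{k-1}$, with $\Phi_n(t,\cdot)$ injective, such that:
\begin{enumerate}
\item $H_n(t,Z,W)\to(Z-t,0)$ locally uniformly;
\item if $(Z^m,W)=H_n(t,Z',W')$, then $f_{\lam_n(t)}^{N_n}$ sends $\Phi_n(t,Z,W)$ to $\Phi_n(t,Z',W')$;
\item every $t\in\partial\Mm_m$ is the limit of a sequence $t_n$ with $\lam_n(t_n)\in\Supp T$ for large $n$.
\end{enumerate}
\end{main}

In other words, an iterate acts like $Z^m+t$ in one direction and expands the other $k-1$ directions very strongly.

As in \cite{McM}, we renormalize near a parameter where the postcritical set meets a repelling set. Three obstacles arise when $k\geq2$. The critical point may be a complicated singularity. The intersection may be a tangency. Most seriously, the kernel of the differential may come back tangent to the set of critical values, as happens for $(z,w)\mapsto(w^2,z^2+\lam)$ after an odd number of steps. Since the family is given, we cannot perturb these obstacles away.

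We deal with them by means of an idea of Bianchi \cite{Bi}. Every inverse branch whose image meets an analytic set adds a definite volume to the forward image of that set. Hence a set of slow volume growth cannot meet all the branches of a large enough system. Bianchi used this to prove that Misiurewicz parameters are bifurcation parameters for polynomial-like maps. We apply it to the loci where the renormalization degenerates, and show that almost all inverse branches avoid them. This removes the first two obstacles. It also shows that the third one comes from a \emph{non-singular} invariant foliation, and we then renormalize along a leaf.

Section \ref{s2} contains the volume estimates and their consequences for the currents $T^p$. The renormalization is built in Section \ref{s3}, and the dimension is computed in Section \ref{s4}.

\section{Families of endomorphisms of $\P^k$}\label{s2}

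\subsection{Bifurcation currents}

The facts in this subsection can be found in \cite{BB,DS}. The manifold $M$ is connected. We write $f(\lam,x)=(\lam,f_\lam(x))$, and denote by $\pi$ the projection to $M$ and by $\omega$ the Fubini--Study form. We let $C_f$ be the critical divisor and set $PC_n:=f(C_f)\cup\dots\cup f^n(C_f)$.

The forms $d^{-n}(f^n)^*\omega$ converge, with locally uniform convergence of the potentials, to a current $\Tt$ with $f^*\Tt=d\,\Tt$. The slices of $\Tt^k$ are the measures $\mu_\lam$. The function $L$ is continuous and psh, and
\begin{equation}\label{bb}
\pi_*\big(f^n_*[C_f]\wedge\Tt^k\big)=d^{kn}\,T\qquad(n\geq0).
\end{equation}
Locally over $M$, the Jacobian of a lift of $f$ provides a function $\iota$, continuous with values in $[-\infty,\infty)$, such that
\begin{equation}\label{iota}
dd^c\iota=[C_f]-c_0\Tt,\qquad\int\iota(\lam,\cdot)\,d\mu_\lam=L(\lam),\qquad c_0=(k+1)(d-1).
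\end{equation}
Since $T$ and $\Tt$ have continuous potentials, wedging with them is continuous on positive closed currents. For the same reason, if $Y$ is analytic then $[Y]\wedge T^j$ gives no mass to nowhere dense analytic subsets of $Y$.

The set $J_\lam$ is totally invariant and lower semicontinuous in $\lam$. The preimages of any point outside the exceptional set of $f_\lam$ equidistribute towards $\mu_\lam$. The exceptional set is a totally invariant proper algebraic subset, so it lies in the critical set of an iterate.

\subsection{Repellers and volume growth}

\begin{defi}
A \emph{repeller} over a connected open set $U\subset M$ consists of a bounded domain $B$ in an affine chart of $\P^k$ that meets every $J_\lam$, $\lam\in U$, a compact set $K\subset B$, and inverse branches $g_1,\dots,g_\ell:U\times B\to U\times K$ of iterates of $f$.

It is \emph{large} if $B$ is a ball, the $g_i$ are distinct branches of the same iterate $f^N$, they extend to a neighbourhood of $U\times\overline B$, and $\ell>d^{(k-1)N}$.
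\end{defi}

There is a large repeller over a neighbourhood of any given parameter. This follows from the count of inverse branches by Briend and Duval \cite{BD}; see \cite[Proposition 3.3 and Lemma 3.4]{Bi} and \cite{BBD}.

For a finite word $a=a_1\dots a_j$ we set $g_a=g_{a_1}\circ\dots\circ g_{a_j}$. We use the same symbol for its action on a fibre. These maps contract the Kobayashi metric of $B$ uniformly. Thus, for an infinite word $\alpha$, the maps $g_{\alpha|n}$ converge uniformly and exponentially fast to a holomorphic graph $\gamma_\alpha$, and $\gamma_\alpha(\lam)\in J_\lam$. The expression \emph{almost every graph} refers to the uniform Bernoulli measure on words. We denote by $\nu_\lam$ the distribution of $\gamma_\alpha(\lam)$.

The next lemma is the counting argument of \cite[Section 3]{Bi}, applied to local analytic sets.

\begin{lemma}\label{gap}
Consider a large repeller over a disc $D$, a ball $B'\Subset B$, and open sets $O'\Subset O\subset D\times B$. There is a constant $C$ such that, for every analytic subset $\Sigma$ of $O$ of pure dimension at most $k-1$,
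\[
\#\big\{a:\ |a|=j,\ g_a(D\times B')\cap\Sigma\cap O'\neq\emptyset\big\}\leq C\vol(\Sigma)\,d^{(k-1)Nj}.
\]
In particular, almost every graph avoids any given countable union of locally closed analytic sets of dimension at most $k-1$.
\end{lemma}

\begin{proof}
Fix $O'\Subset O''\Subset O$. By the Cauchy estimates there is $r>0$, independent of $a$, with the following property: if $y\in D\times B'$ and $g_a(y)\in O'$, then $g_a$ sends the ball of centre $y$ and radius $r$ into $O''$. If also $g_a(y)\in\Sigma$, Lelong's inequality bounds from below the volume of $g_a^{-1}(\Sigma)$ in this ball. Distinct words of length $j$ give branches with disjoint images. So the number to be estimated is at most a constant times
\[
\int_{\Sigma\cap O''}\big((f^{Nj})^*\omega+dd^c|\lam|^2\big)^{\dim\Sigma}.
\]
The form in brackets has local potentials of size $O(d^{Nj})$, and the Chern--Levine--Nirenberg inequality gives the bound. The last assertion follows, since there are $\ell^j$ words of length $j$.
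\end{proof}

The same comparison works for psh functions.

\begin{lemma}\label{polar}
For a large repeller, the measures $\nu_\lam$ give no mass to pluripolar sets.
\end{lemma}

\begin{proof}
Fix $\lam$. A pluripolar set is contained in $\{w=-\infty\}$ for some $\omega$-psh function $w\leq-1$ on $\P^k$. The function $v=-\log(-w)$ satisfies $dv\wedge d^cv\leq\omega+dd^cv$. Hence
\[
\sum_{|a|=j}\|\nabla(v\circ g_a)\|^2_{L^2(B)}\lesssim\int dv\wedge d^cv\wedge(f_\lam^{Nj})^*\omega^{k-1}\leq d^{(k-1)Nj}.
\]
Let $m_a$ be the mean of $v\circ g_a$ on $B$, and $m_j$ the average of $m_a$ over $|a|=j$. The Poincar\'e inequality gives $|m_{ai}-m_a|\lesssim\|\nabla(v\circ g_a)\|_{L^2(B)}$ for each letter $i$. Therefore $|m_{j+1}-m_j|\lesssim(d^{(k-1)N}/\ell)^{j/2}$, and $(m_j)$ is bounded. The $m_j$ are the integrals of $v$ against probability measures converging to $\nu_\lam$. As $v$ is upper semicontinuous, $\int v\,d\nu_\lam>-\infty$.
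\end{proof}

In particular, no non-empty open piece of $\Supp\nu_\lam$ lies in a local hypersurface.

\subsection{Misiurewicz hypersurfaces}

\begin{defi}
A hypersurface in an open subset of $M$ is a \emph{Misiurewicz hypersurface} if it is locally of the form $\{u\circ\gamma=0\}$. Here $\gamma$ is a graph of a repeller, $u$ is a holomorphic function near this graph whose zero set lies in some $PC_n$, and $u\circ\gamma(\lam):=u(\lam,\gamma(\lam))$ is not identically zero.
\end{defi}

The next statement is a form of the known criterion for belonging to $\Supp T^p$; see \cite{BE,Ga,AGMV} for $k=1$ and \cite{BBD,Bi,AB,GTV} in higher dimension.

\begin{prop}\label{criterion}
Let $X$ be a Misiurewicz hypersurface, and let $Y$ be an analytic set of pure dimension with no component in $X$. For every $j\geq0$,
\[
\Supp\big([X\cap Y]\wedge T^j\big)\subset\Supp\big([Y]\wedge T^{j+1}\big).
\]
\end{prop}

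\begin{proof}
By pulling the family back to a resolution of $Y$, we can assume that $Y=M$. Let $U$ be a small neighbourhood of a point of $\Supp([X]\wedge T^j)$, in which $X=\{u\circ\gamma_\alpha=0\}$. Let $\beta$ be a K\"ahler form on $U$, and set $S=T^j\wedge\beta^{\dim M-j-1}$.

For large $n$ the functions $\psi_n=u\circ g_{\alpha|n}$ are defined on $U\times B$, and they converge uniformly to $u\circ\gamma_\alpha\circ\pi$. Thus
\[
[\psi_n=0]\wedge\Tt^k\wedge\pi^*S\longrightarrow\Tt^k\wedge\pi^*\big([u\circ\gamma_\alpha=0]\wedge S\big).
\]
The limit is non-zero on $U\times B$, because $\mu_\lam(B)>0$ for all $\lam$. Each set $\{\psi_n=0\}$ lies in some $PC_{n'}$. So $f^i_*[C_f]\wedge\Tt^k\wedge\pi^*S\neq0$ over $U$ for some $i$. By \eqref{bb}, $T\wedge S\neq0$ on $U$.
\end{proof}

Conversely, Misiurewicz hypersurfaces approximate $T$. For $k=1$, results of this kind go back to Dujardin and Favre \cite{DF}.

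\begin{prop}\label{density}
Almost every graph $\gamma$ of a large repeller over $U$ is contained in no $PC_n$ and satisfies $d^{-kn}\gamma^*f^n_*[C_f]\to T$ on $U$.
\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{polar}. The second is local. Set $\iota_n=d^{-kn}f^n_*\iota$. By \eqref{iota},
\[
dd^c\iota_n=d^{-kn}f^n_*[C_f]-c_0d^{-n}\Tt.
\]
For fixed $\lam$, the functions $w_n=d^n(\iota_n(\lam,\cdot)-L(\lam))$ satisfy $dd^cw_n\geq-c_0\Tt$ on the fibre and have zero $\mu_\lam$-mean. They are therefore bounded in $L^1$, and bounded above by a constant $C$. The series $\sum n^{-2}(w_n-C)$ is then finite outside a pluripolar set. By Lemma \ref{polar}, $\iota_n(\lam,\cdot)\to L(\lam)$ holds $\nu_\lam$-almost everywhere.

By Fubini's theorem, almost every graph satisfies $\iota_n\circ\gamma\to L$ Lebesgue almost everywhere. These functions are locally uniformly bounded above. Up to a term $O(d^{-n})$, they are psh potentials of $d^{-kn}\gamma^*f^n_*[C_f]$. So they converge to $L$ in $L^1_{loc}$.
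\end{proof}

\section{Every bifurcation renormalizes to $z^m+t$}\label{s3}

In this section we construct the maps $\Phi_n$ and $H_n$ of Theorem \ref{B}. We first find an orbit that leaves a large repeller, passes through a critical point of the simplest type, and comes back transversally. We then study the directions that can be reached from the kernel of the differential, and finally rescale.

Call a point of the reduced critical set of $f^n$ \emph{ordinary} if, at this point, that set is smooth, is immersed by $f^n$, and is submersed onto $M$ by $\pi$. The germ of $f^n$ is then a finite map branched along a smooth hypersurface, hence a cyclic covering. In suitable coordinates it reads
\begin{equation}\label{fold}
(\lam,z,w)\longmapsto(\lam,u,v)=(\lam,z^m,w),\qquad m\geq2.
\end{equation}
Here $(\lam,u,v)$ can be any coordinates in which the critical values of the germ form $\{u=0\}$.

The critical points of $f^n$ that are not ordinary form an analytic set $\Sigma_n$ of codimension at least $2$ in $M\times\P^k$. The parameters over which some $\Sigma_n$ has a fibre of dimension $k-1$ form a countable union $M^\dagger$ of proper analytic subsets of $M$.

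\emph{We fix an embedded disc $D\subset M$, not contained in $M^\dagger$, on which $L$ is not harmonic.} In Theorem \ref{B} we take $D=M$. In this section we restrict the family to $D$, which we shrink freely. Over $D$, every $\Sigma_n$ has dimension at most $k-1$.

\subsection{A transverse critical connection}

Take a large repeller over a neighbourhood of a bifurcation parameter of $D$. By Proposition \ref{density} and Lemma \ref{gap}, it has a graph $\gamma$ that meets some $PC_n$ at a parameter $\lam_0$, is contained in no $PC_n$, and avoids all the sets $f^n(\Sigma_n)$.

No iterate is critical at $\gamma(\lam_0)$, so this point and its preimages are not exceptional. One of these preimages is critical, and has in turn a preimage in $B$. We obtain a critical point $(\lam_0,c_0)\in D\times B$ of an iterate $F=f^{n_0}$, with $F(\lam_0,c_0)=(\lam_0,\gamma(\lam_0))$. It is ordinary, by the choice of $\gamma$.

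Choose a polydisc chart $O$ around this point in which $F$ has the form \eqref{fold}, and set $\Cc=\{z=0\}$ and $\Vv=\{u=0\}$. After enlarging $K$, we can assume that $O$ and $F(O)$ lie in $D\times K$. We fix concentric balls $K\subset B'\Subset B''\Subset B$. Note for later use that $u$ is the restriction of a function defined over a neighbourhood of $\lam_0$ in $M$, whose zero set lies in $PC_{n_0}$.

\begin{lemma}\label{transverse}
Some graph of the repeller meets $\Vv$ transversally.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_\alpha$, take $\lam_0=0$, and let $\nu$ be the order of $u\circ\gamma$ at $0$. We can assume that $u\circ\gamma$ has no other zero. Set $\psi_n=u\circ g_{\alpha|n}$ and $\Vv_n=\{\psi_n=0\}$. Since $\psi_n\to u\circ\gamma$ exponentially fast, $\Vv_n$ has locally bounded volume and lies in $\{|\lam|\leq r_n\}$, with $r_n$ exponentially small. Since $\psi_n\circ f^{Nn}=u$, we have $|d\psi_n|\geq e^{-Cn}$.

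For $y\in B''$ and $|\tau|\leq1$, the line $\lam\mapsto(\lam,y+\lam\tau)$ meets $\Vv_n$ in $\nu$ points, counted with multiplicity. Let $Q_n(y,\tau)$ be the product of the values of $\partial_\tau\psi_n:=(\partial_\lam+\tau\cdot\partial_x)\psi_n$ at these points. It is holomorphic and uniformly bounded.

We claim that $|Q_n(y_n,\tau_n)|\geq e^{-2\nu Cn}$ for some $y_n\in B'$ and some $\tau_n$. Set $\delta=e^{-2Cn}$ and cover the relevant part of $\Vv_n$ by $O(\delta^{-2k})$ balls of radius $\delta$. If $|\partial_\tau\psi_n|\leq\delta$ somewhere in one of these balls, then $|\partial_\tau\psi_n|\lesssim\delta$ at its centre. This confines $\tau$ to a set of measure $O(\delta^2e^{2Cn})$. For each $\tau$, the $y$ whose line meets the ball have measure $O(\delta^{2k})$. The pairs $(y,\tau)$ for which some factor of $Q_n$ is at most $\delta$ in modulus thus have measure $O(e^{-2Cn})$. The claim follows.

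By Jensen's formula, the zero set $Z_n$ of $Q_n(\cdot,\tau_n)$ has volume $O(n)$ in a fixed neighbourhood of $\overline{B'}$. Apply Lemma \ref{gap} to $\{0\}\times Z_n$. It gives a word $a$ of length $O(\log n)$ such that $g_a(\{0\}\times B')$ does not meet this set. So there is a graph $\gamma'$ of the repeller such that $Z_n$ avoids the ball of centre $\gamma'(0)$ and radius $n^{-C'}$.

For $y$ in this ball, the $\nu$ intersection points are given by holomorphic functions $\lam=\Lambda_i(y)$, which are everywhere distinct and bounded by $r_n$. For large $n$, Rouch\'e's theorem solves each equation $\lam=\Lambda_i(\gamma'(\lam)-\lam\tau_n)$ in $\{|\lam|<2r_n\}$. The $\nu$ zeros of $\psi_n\circ\gamma'$ are thus distinct, hence simple. The graph $g_{\alpha|n}\circ\gamma'$ is the required one.
\end{proof}

We shrink $D$ around this transverse intersection. A set of graphs of positive measure then meets $\Vv$ transversally, and this remains true if we shrink $D$ further.

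\subsection{An invariant foliation}

By Lemma \ref{polar}, after shrinking $D$ there is a word $a_0$ with $g_{a_0}(D\times B)\subset F(O)\setminus\Vv$. Choose a branch $g_0=F^{-1}\circ g_{a_0}:D\times B\to O$. In what follows, $b$ denotes a possibly empty word in the letters $0,1,\dots,\ell$.

Along $\Cc$, the kernel of $DF$ is spanned by $e=\partial_z$. For $(\lam,c)\in\Cc$ and $x\in B$, set
\begin{align*}
I_{\lam,c}&=\{\varphi\in H^\infty(B):\ d(\varphi\circ g_b)(e)=0\text{ at }(\lam,c)\text{ for all }b\},\\
\Nn_{\lam,c}(x)&=\bigcap_{\varphi\in I_{\lam,c}}\ker d\varphi(x).
\end{align*}

\begin{lemma}\label{foliation}
The distribution $\Nn_{\lam,c}$ is a non-singular foliation of $B$, and $e\in\Nn_{\lam,c}(c)$. The maps $g_0,\dots,g_\ell$ and $F|_O$ send leaves into leaves. Outside a finite union of locally closed analytic subsets of $\Cc$ of dimension at most $k-1$, the foliation depends holomorphically on $(\lam,c)$.
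\end{lemma}

\begin{proof}
The space $I=I_{\lam,c}$ is stable under composition with the $g_i$. Hence $Dg_i\,\Nn(x)\subset\Nn(g_i(x))$. The set where $\dim\Nn$ is not minimal is therefore a proper analytic subset of $B$ that is stable under the $g_i$. If it were non-empty it would contain $\Supp\nu_\lam$, against Lemma \ref{polar}. So $\Nn$ has constant codimension $r$, and is a foliation invariant under the $g_i$. The empty word gives $e\in\Nn(c)$. Since $F\circ g_0=g_{a_0}$, the inclusion $DF\,\Nn\subset\Nn$ holds on the image of $g_0$. It extends to the fibre of $O$ by the identity theorem.

To study the dependence on $(\lam,c)$, we reduce to finite dimension. The operator $A_\lam\varphi=\varphi\circ g_1$ on $H^\infty(B)$ is compact and holomorphic in $\lam$. Let $x_\lam$ be the fixed point of $g_1$. After shrinking $D$, choose $\kappa>0$ smaller than the moduli of the eigenvalues of $Dg_1(x_\lam)$, such that the circle of radius $\kappa$ avoids the spectrum of $A_\lam$. Let $P_\lam$ be the spectral projector for the exterior of this circle. It has finite rank and is holomorphic in $\lam$. It preserves the closed invariant subspace $I$, because the resolvent set of $A_\lam$ is connected.

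If $P_\lam\varphi=0$, then $\|\varphi\circ g_1^j\|=O(\kappa^j)$, which forces $d\varphi(x_\lam)=0$. Thus the differentials of the elements of $E_{\lam,c}:=I\cap\operatorname{Im}P_\lam$ have rank $r$ at $x_\lam$, and so near $x_\lam$. Since $E_{\lam,c}$ is stable under $A_\lam$ and $g_1^j\to x_\lam$, they have rank $r$ on all of $B$. So $E_{\lam,c}$ already defines $\Nn_{\lam,c}$.

Finally, $E_{\lam,c}$ is the common kernel of a family of holomorphic linear forms on a vector bundle over $\Cc$. It is a holomorphic subbundle outside a proper analytic subset. Outside a proper analytic subset of the complement, $r$ is constant. As $\dim\Cc=k$, the assertion follows.
\end{proof}

By Lemma \ref{gap}, almost every graph avoids the image under $F$ of the exceptional subsets in Lemma \ref{foliation}. We change notation accordingly. From now on, $\gamma=\gamma_\alpha$ is a graph that meets $\Vv$ transversally at a point $F(\lam_0,c_0)$, and $\Nn_{\lam,c}$ is holomorphic near $(\lam_0,c_0)$. We choose a holomorphic section $c(\lam)$ of $\Cc$ through this point and set $\Nn_\lam=\Nn_{\lam,c(\lam)}$. We write $d_\Nn$ for the differential along the leaves.

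\begin{lemma}\label{adapted}
There are fibred coordinates $(z,w,y)$ centred at $(\lam_0,c_0)$ and $(u,v,y)$ centred at its image, with the same function $u$ as before, in which $F(z,w,y)=(z^m,w,y)$ and the leaves are the level sets of $y\in\C^r$.
\end{lemma}

\begin{proof}
Let $y$ be a submersion defining $\Nn_\lam$ near $F(\lam_0,c_0)$. The map $y\circ F$ is constant on leaves, so the rank of its differential is constant along each local leaf. If this rank were less than $r$ at $c_0$, the local leaf through $c_0$ would consist of critical points of $F$. This is impossible, since that leaf is tangent to $e$, which is transverse to $\Cc$. So $y\circ F$ is a submersion, that is, $dy$ is surjective on $\operatorname{Im}DF=\ker du$. We can thus complete $(u,y)$ to coordinates and use \eqref{fold}.
\end{proof}

\begin{lemma}\label{reach}
Let $s\not\equiv0$ be a holomorphic section of $\Nn_{\lam_0}^*$ over $B'$ that is closed along the leaves. There is a word $b$ such that $s(Dg_b(c_0)\,e)\neq0$.
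\end{lemma}

\begin{proof}
Near $x_{\lam_0}$ we have $s=d_\Nn\varphi$ for a bounded holomorphic function $\varphi$. For large $j$, the function $\varphi\circ g_1^j$ is defined on $B$. If the conclusion fails, this function belongs to $I_{\lam_0,c_0}$, and is therefore constant on leaves. Then $s$ vanishes on the open set $g_1^j(B)$, a contradiction.
\end{proof}

\subsection{Rescaling}

Set $\psi_n=u\circ g_{\alpha|n}$. These functions converge uniformly to $\psi_\infty=u\circ\gamma$, which depends only on $\lam$ and has a simple zero at $\lam_0$. So, after shrinking $D$, the set $\{\psi_n=0\}$ is a graph $\{\lam=\Lambda_n(x)\}$ over $B$, and $\Lambda_n\to\lam_0$. Define
\[
s_n(x)=d_\Nn\psi_n(\Lambda_n(x),x),\qquad\eps_n=\sup_{B'}\|s_n\|.
\]
We view the $s_n$ as vector-valued holomorphic functions, by means of a trivialization of the bundle $\Nn$ over $D\times B$. Clearly $\eps_n\to0$.

\begin{lemma}\label{limit}
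Along a subsequence, $s_n/\eps_n$ converges on $B'$ to a section $s\not\equiv0$ of $\Nn_{\lam_0}^*$ that is closed along the leaves. If moreover $x_n\to x_\infty\in B'$ and $\lam_n=\Lambda_n(x_n)$, then $\psi_n(\lam_n,\cdot)/\eps_n$, restricted to a plaque of $\Nn_{\lam_n}$ of small fixed size around $x_n$, converges to a primitive of $s$.
\end{lemma}

\begin{proof}
By Lemma \ref{adapted}, $d_\Nn u$ does not vanish, so $\eps_n\geq e^{-Cn}$. Hence $\eps_{n+1}\gtrsim\eps_n$ along a subsequence. On the other hand, $\psi_{n+1}=\psi_n\circ g_{\alpha_{n+1}}$ gives $\eps_{n+1}\lesssim\sup_K\|s_n\|$. By Montel's theorem, $s_n/\eps_n$ has a non-zero limit $s$ along a further subsequence.

Let $S_n$ be the supremum of $\|d_\Nn\psi_n(\lam_n,\cdot)\|$ on the plaque. As $\psi_n(\lam_n,x_n)=0$, we have $|\psi_n(\lam_n,\cdot)|\lesssim S_n$ there, and so $|\lam_n-\Lambda_n|\lesssim S_n$. Since $\partial_\lam d_\Nn\psi_n\to0$ locally uniformly, we get
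\[
d_\Nn\psi_n(\lam_n,x)=s_n(x)+o(S_n)
\]
on the plaque. It follows that $S_n\lesssim\eps_n$ and that $d_\Nn\psi_n(\lam_n,\cdot)/\eps_n\to s$. This proves the second assertion, and shows that $s$ is closed along the leaves.
\end{proof}

We can now build the renormalization.

\begin{prop}\label{renorm}
There are $\lam_n(t)\in D$, $N_n$, $\Phi_n$ and $H_n$ satisfying assertions (1) and (2) of Theorem \ref{B}. In addition:
\begin{enumerate}
\item[(a)] the first component of $H_n$ is a non-zero constant multiple of $u\circ h_n\circ\Phi_n$, where $h_n$ is an inverse branch of an iterate of $f$;
\item[(b)] for every $R$ there is $R'$ such that, for large $n$ and $|t|\leq R$, the set $J_{\lam_n(t)}$ contains a point $\Phi_n(t,Z,W)$ with $|Z|\leq R'$ and $|W|\leq1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the subsequence and the section $s$ of Lemma \ref{limit}, and the word $b$ given by Lemma \ref{reach}. Set $h_n=g_{\alpha|n}\circ g_b$. In the coordinates of Lemma \ref{adapted}, on a small polydisc independent of $n$,
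\[
h_n(\lam,z,w,y)=\big(\psi(\lam,z,w,y),\,\chi(\lam,z,w,y),\,\theta(\lam,y)\big).
\]
The three components depend on $n$. The last one does not depend on $(z,w)$, because $h_n$ preserves the foliation. As $h_n$ converges uniformly to $\gamma(\lam)$, its derivatives in $(z,w,y)$ are bounded by a sequence $\delta_n\to0$.

By the contraction principle, the equations $\chi(\lam,0,w,y)=w$ and $\theta(\lam,y)=y$ have a unique solution, which is holomorphic in $\lam$. We translate both charts by this solution, so that it becomes $(0,0)$. Then
\begin{equation}\label{small}
|\chi|\lesssim\delta_n(|z|+|w|+|y|),\qquad|\theta|\lesssim\delta_n|y|.
\end{equation}
The function $\psi(\lam,0,0,0)$ converges to $\psi_\infty$, so it has a simple zero $\lam_n\to\lam_0$. Apply Lemma \ref{limit} to the image under $g_b$ of the plaque $\{\lam=\lam_n,\ y=0\}$. We find that $\psi(\lam_n,z,w,0)/\eps_n$ converges to a holomorphic function whose $z$-derivative at the origin is non-zero, by the choice of $b$. With $a_n=\partial_z\psi(\lam_n,0,0,0)$, we deduce that $|a_n|\asymp\eps_n$ and that, as $\lam\to\lam_0$ and $n\to\infty$,
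\begin{equation}\label{taylor}
\psi=\big(\psi_\infty'(\lam_0)+o(1)\big)(\lam-\lam_n)+a_n\big(z+O(|w|+|z|^2)\big)+O(|y|).
\end{equation}

Choose $\rho_n$ with $\rho_n^{m-1}=a_n$, and write $W=(W_1,W_2)\in\C^{k-1-r}\times\C^r$. Define
\begin{gather*}
\lam_n(t)=\lam_n-\frac{\rho_n^m\,t}{\psi'_\infty(\lam_0)},\qquad
\Phi_n:\ (z,w,y)=\big(\rho_nZ,\ \rho_n\delta_n^{1/2}W_1,\ \rho_n^{m+1}W_2\big),\\
H_n=\Big(\frac{\psi}{\rho_n^m},\ \frac{\chi}{\rho_n\delta_n^{1/2}},\ \frac{\theta}{\rho_n^{m+1}}\Big)\circ\Phi_n.
\end{gather*}
Assertion (1) follows from \eqref{small} and \eqref{taylor}. The relation $(Z^m,W)=H_n(t,Z',W')$ says that $F(\Phi_n(t,Z,W))=h_n(\Phi_n(t,Z',W'))$, which gives (2). Property (a) holds by construction.

To prove (b), fix $\lam=\lam_n(t)$ with $|t|\leq R$. The polydisc contains a point of $J_\lam$, namely a preimage of $\gamma(\lam)$ under $F$. The multivalued map $F^{-1}\circ h_n$ sends the polydisc into a compact part of itself and preserves $J_\lam$. By \eqref{small}, $y$ tends to $0$ along its orbits. So $J_\lam$ contains a point of the polydisc with $y=0$. On $\{y=0\}$, by \eqref{small} and \eqref{taylor}, one step replaces $\sigma=(|z|+|w|)/|\rho_n|$ by at most
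\[
C(R+\sigma)^{1/m}+C\delta_n\sigma.
\]
After finitely many steps, $\sigma$ is bounded in terms of $R$ alone. After one more, $|W_1|=O(\delta_n^{1/2})$.
\end{proof}

\section{Hausdorff dimension of the bifurcation loci}\label{s4}

\subsection{Cantor families of Misiurewicz hypersurfaces}

The only result we need from dimension one is the following. It says that the hyperbolic dimension of $q_t$ has supremum $2$ on $\partial\Mm_m$.

\begin{teo}[Shishikura \cite{Sh}; see also \cite{TL,McM}]\label{shishikura}
Let $m\geq2$ and $\eps>0$. There are $t_0\in\partial\Mm_m$, a Jordan domain $\Delta$, and finitely many inverse branches $\varphi_1,\varphi_2,\dots$ of iterates of $q_{t_0}$, defined near $\overline\Delta$, such that the sets $\varphi_i(\overline\Delta)$ are disjoint and contained in $\Delta$, and the limit set has Hausdorff dimension greater than $2-\eps$.
\end{teo}

We transfer these limit sets to the parameter space, following the scheme of \cite{Sh}.

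\begin{prop}\label{cantor}
Let $D\subset M$ be as in Section \ref{s3}, and let $0<\eps<1$. There are an open set $V\subset M$, a compact set $E\subset\C$ with $\dim_HE>2-\eps$, and Misiurewicz hypersurfaces $X_\xi\subset V$, for $\xi\in E$, such that:
\begin{enumerate}
\item $X_\xi\cap D$ is non-empty and discrete;
\item $\dist(\lam,\lam')\gtrsim|\xi-\xi'|^{1+\eps}$ for all $\lam\in X_\xi$ and $\lam'\in X_{\xi'}$;
\item $\dim_HJ_\lam\geq(2-\eps)/(1+\eps)$ for all $\lam\in V$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The model.} Let $m$ be given by Proposition \ref{renorm}, and apply Theorem \ref{shishikura}. For $t$ near $t_0$ the branches persist. Their limit set consists of points $\xi_\alpha(t)$ that move holomorphically, and its dimension stays above $2-\eps$.

The functions $t\mapsto q_t^j(0)$ do not form a normal family at $t_0$. By Montel's theorem, some equation $q_t^j(0)=\xi_\alpha(t)$, with $j\geq1$, has an isolated solution $t_1\neq0$ near $t_0$. The point $0$ is then in the Julia set of $q_{t_1}$, so the orbit of $t_1$ avoids $0$. Compose the inverse branch along this orbit with a long initial word of $\alpha$. This gives an inverse branch $\varphi_0$, defined near $\overline\Delta$, and a word $\alpha_0$ such that
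\begin{equation}\label{model}
t\longmapsto\varphi_0(t,\xi_{\alpha_0}(t))-t\quad\text{has an isolated zero at }t_1.
\end{equation}
Let $D_1$ be a small disc around $t_1$.

\emph{The perturbed system.} Each $\varphi_i$ is a composition of branches of $Z\mapsto(Z-t)^{1/m}$. Replace each of these by $H_n$ followed by the corresponding $m$-th root in the first coordinate. By Theorem \ref{B}(1)--(2), we obtain inverse branches $\tilde\varphi_i$ of iterates of $f_{\lam_n(t)}$, written in the chart $\Phi_n$. They are defined near the closure of the box $\mathcal B=\Delta\times\{|W|<1\}$, and converge there to $(\varphi_i(t,Z),0)$, uniformly for $t\in\overline{D_1}$.

The box meets the Julia set. Indeed, for $t\neq0$ the preimages under $q_t$ of any point of $\C$ accumulate on the whole Julia set of $q_t$, which meets $\Delta$. By compactness, for $t\in\overline{D_1}$ every $Z$ with $|Z|\leq R'$ has a preimage of bounded order in a fixed compact subset of $\Delta$. The set of $m$-th roots of a number varies continuously with it. So, for large $n$, the point given by Proposition \ref{renorm}(b) has a preimage in $\mathcal B$.

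Complete $t$ to coordinates $(t,t')$ on $M$, with $D=\{t'=0\}$, and use the chart $\Phi_n(t,\cdot)$ for all small $t'$. The inverse branches $\tilde\varphi_i$ extend to small $t'$. So does the first component $\Psi_n$ of $H_n$, by Proposition \ref{renorm}(a) and because $u$ is defined over $M$. The zero set of $\Psi_n$ lies in some $PC_{n'}$.

Let $V=D_1\times\{|t'|<r_n\}$, where $r_n$ is so small that $\mathcal B$ meets $J_\lam$ for $\lam\in V$, and that the convergences $\tilde\varphi_i\to(\varphi_i,0)$ and $\Psi_n\to Z-t$ remain uniform near $\overline V$. For large $n$ the $\tilde\varphi_i$, $i\geq1$, form a repeller locally over $V$. Denote its graphs by $\Gamma_\alpha$, and set
\[
\Xi_\alpha(\lam)=\Psi_n\big(\lam,\tilde\varphi_0(\lam,\Gamma_\alpha(\lam))\big).
\]
Uniformly in $\alpha$, we have $\Gamma_\alpha\to(\xi_\alpha(t),0)$ and $\Xi_\alpha\to\varphi_0(t,\xi_\alpha(t))-t$.

By \eqref{model} and Rouch\'e's theorem, if $\alpha$ shares a long enough prefix with $\alpha_0$ and $n$ is large, then $\Xi_\alpha(\cdot,0)$ has a zero in $D_1$ and is not identically zero. Let $E$ be the set of the corresponding points $\xi=\xi_\alpha(t_1)$, and let $X_\xi=\{\Xi_\alpha=0\}$. The set $E$ is a conformal copy of the limit set. The $X_\xi$ are Misiurewicz hypersurfaces satisfying (1).

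\emph{Separation.} Call a pair of points of $\mathcal B$ \emph{horizontal} if $|W-W'|\leq|Z-Z'|$. The divided differences of the $\varphi_i$ on $\overline\Delta$ are continuous and do not vanish, and the Lipschitz constant of $\tilde\varphi_i-(\varphi_i,0)$ tends to $0$. So, for large $n$, each $\tilde\varphi_i$ sends horizontal pairs to horizontal pairs. It multiplies $Z-Z'$ by the divided difference of $\varphi_i$, up to a factor $1+o(1)$.

Two words with different first letters give a horizontal pair with $|Z-Z'|\gtrsim1$. Now let $\alpha,\alpha'$ have a maximal common prefix of length $j$, and fix $\eta>0$. If $D_1$ is small and $n$ is large, all the divided differences along this prefix are close to those of the model at $t_1$. We get, for all $\lam\in V$,
\[
|\Gamma_\alpha(\lam)-\Gamma_{\alpha'}(\lam)|\asymp|\Xi_\alpha(\lam)-\Xi_{\alpha'}(\lam)|\gtrsim(1-\eta)^j\,|\xi_\alpha(t_1)-\xi_{\alpha'}(t_1)|.
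\]
The last factor is exponentially small in $j$. So, for $\eta$ small, the right-hand side is at least a constant times $|\xi_\alpha(t_1)-\xi_{\alpha'}(t_1)|^{1+\eps}$. We fix such $\eta$, $D_1$ and $n$. Assertion (3) follows, because $\Gamma_\alpha(\lam)\in J_\lam$.

Finally, the $\Xi_\alpha$ are uniformly Lipschitz on $V$. If $\Xi_\alpha(\lam)=\Xi_{\alpha'}(\lam')=0$, then
\[
\dist(\lam,\lam')\gtrsim|\Xi_{\alpha'}(\lam)|=|\Xi_{\alpha'}(\lam)-\Xi_\alpha(\lam)|,
\]
and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
In view of Proposition \ref{renorm}, only (3) remains. The parameters $t_1$ for which $0$ lands on a repelling cycle of $q_{t_1}$ are dense in $\partial\Mm_m$, so it is enough to treat these. For such $t_1$, condition \eqref{model} holds for the system made of the single branch that fixes a point of the cycle. The second step of the previous proof then gives Misiurewicz parameters $\lam_n(t_n)$ with $t_n\to t_1$. They belong to $\Supp T$ by Proposition \ref{criterion}.
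\end{proof}

\subsection{Proof of Theorem \ref{A}}

We prove the first assertion by induction on $p$, for all families at once. It is trivial for $p=0$, where $\Supp T^0=M$. Let $p\geq1$. After replacing $M$ by a small ball centred on $\Supp T^p$, it suffices to show that $\dim_H\Supp T^p=2\dim M$.

We first construct connected, locally closed submanifolds $M=Y_0\supset Y_1\supset\dots\supset Y_{p-1}$ with the following properties: $Y_i$ has codimension $i$, it is not contained in $M^\dagger$, the current $T^{p-i}$ is non-zero on it, and $Y_i$ is an open subset of $Y_{i-1}\cap X_i$ for a Misiurewicz hypersurface $X_i$ of an open subset of $M$.

Suppose that $Y_{i-1}$ is given. Take a large repeller over a neighbourhood in $M$ of a point in the support of $T^{p-i+1}|_{Y_{i-1}}$. Proposition \ref{density}, applied over $Y_{i-1}$, gives for almost every graph $\gamma$
\[
d^{-kn}\,\gamma^*f^n_*[C_f]\wedge T^{p-i}\longrightarrow T^{p-i+1}\neq0\quad\text{on }Y_{i-1}.
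\]
The set $M^\dagger\cap Y_{i-1}$ contains only countably many irreducible hypersurfaces of the open part of $Y_{i-1}$ under consideration. By Lemma \ref{polar}, applied at one point of each, for almost every $\gamma$ none of them is a component of a divisor $\gamma^*f^n_*[C_f]$. Fix such a $\gamma$ and a large $n$, and let $X_i=\{\lam:(\lam,\gamma(\lam))\in f^n(C_f)\}$. We take for $Y_i$ a component of the regular part of $X_i\cap Y_{i-1}$ on which $T^{p-i}\neq0$.

The continuous function $L$ is not pluriharmonic on $Y_{p-1}$. In a chart, it is therefore not harmonic on a non-empty open set of affine discs. One such disc $D\subset Y_{p-1}$ is not contained in $M^\dagger$. Apply Proposition \ref{cantor} to it.

Fix $\xi\in E$ and $\lam\in X_\xi\cap D$. Since $X_\xi\cap D$ is discrete and $Y_{p-1}$ is smooth, the $p$ hypersurfaces $X_\xi,X_1,\dots,X_{p-1}$ meet in codimension $p$ at $\lam$. Applying Proposition \ref{criterion} to $X_{p-1},\dots,X_1$ in turn, and then to $X_\xi$, we obtain
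\[
\lam\in\Supp\big([X_\xi]\wedge T^{p-1}\big)\subset\Supp T^p.
\]
In particular, $T^{p-1}$ is non-zero on the regular part of $X_\xi$. By the induction hypothesis, $X_\xi\cap\Supp T^p$ is non-empty and has dimension $2\dim M-2$.

We conclude by the usual slicing argument. Set $\sigma=(2-\eps)/(1+\eps)$. By Frostman's lemma, $E$ carries a probability measure that gives mass $O(r^{2-\eps})$ to discs of radius $r$. By Proposition \ref{cantor}(2), the $\xi$ for which $X_\xi$ meets a given set $A$ lie in a disc of measure $O((\diam A)^\sigma)$. Summing over the sets of a covering, we see that if $\Supp T^p$ has zero Hausdorff measure in dimension $s+\sigma$, with $s\geq0$, then $X_\xi\cap\Supp T^p$ has zero Hausdorff measure in dimension $s$ for almost every $\xi$. Therefore
\[
\dim_H\Supp T^p\geq2\dim M-2+\frac{2-\eps}{1+\eps}.
\]
Letting $\eps\to0$ proves the first assertion.

The argument also shows that the open set $V$ of Proposition \ref{cantor} meets $\Supp T^p$, inside any prescribed ball centred on $\Supp T^p$. By Proposition \ref{cantor}(3), for each $\eps$ the inequality $\dim_HJ_\lam\geq(2-\eps)/(1+\eps)$ thus holds on a dense open subset of $\Supp T^p$. Intersecting these sets along a sequence $\eps\to0$ gives the second assertion. \qed

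\begin{thebibliography}{AGMV}

\bibitem[AB]{AB} M. Astorg, F. Bianchi, \emph{Higher bifurcations for polynomial skew products}, J. Mod. Dyn. 18 (2022).

\bibitem[AGMV]{AGMV} M. Astorg, T. Gauthier, N. Mihalache, G. Vigny, \emph{Collet, Eckmann and the bifurcation measure}, Invent. Math. 217 (2019).

\bibitem[BB]{BB} G. Bassanelli, F. Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\P^k$}, J. Reine Angew. Math. 608 (2007).

\bibitem[BeBi]{BeBi} F. Berteloot, F. Bianchi, \emph{Perturbations d'exemples de Latt\`es et dimension de Hausdorff du lieu de bifurcation}, J. Math. Pures Appl. 116 (2018).

\bibitem[BBD]{BBD} F. Berteloot, F. Bianchi, C. Dupont, \emph{Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\P^k$}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[BeBu]{BeBu} F. Berteloot, X. Buff, \emph{On the stability of holomorphic families of endomorphisms of $\P^k$}, Rev. Mat. Iberoam. 42 (2026).

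\bibitem[Bi]{Bi} F. Bianchi, \emph{Misiurewicz parameters and dynamical stability of polynomial-like maps of large topological degree}, Math. Ann. 373 (2019). Numbering refers to the preprint of December 2016.

\bibitem[BJX]{BJX} F. Bianchi, Z. Ji, J. Xie, \emph{Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces}, arXiv:2611.06211.

\bibitem[BT]{BT} F. Bianchi, J. Taflin, \emph{Bifurcations in the elementary Desboves family}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem[Bie]{Bie} S. Biebler, \emph{Latt\`es maps and the interior of the bifurcation locus}, J. Mod. Dyn. 15 (2019).

\bibitem[BD]{BD} J.-Y. Briend, J. Duval, \emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\C\P^k$}, Acta Math. 182 (1999).

\bibitem[BE]{BE} X. Buff, A. Epstein, \emph{Bifurcation measure and postcritically finite rational maps}, in Complex Dynamics: Families and Friends, A K Peters, 2009.

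\bibitem[DeM]{DeM} L. DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

\bibitem[DS]{DS} T.-C. Dinh, N. Sibony, \emph{Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, in Holomorphic Dynamical Systems, Lecture Notes in Math. 1998, Springer, 2010.

\bibitem[Du1]{Du1} R. Dujardin, \emph{Non-density of stability for holomorphic mappings on $\P^k$}, J. \'Ec. polytech. Math. 4 (2017).

\bibitem[Du2]{Du2} R. Dujardin, \emph{Geometric methods in holomorphic dynamics}, Proceedings of the ICM 2022, arXiv:2109.04185.

\bibitem[DF]{DF} R. Dujardin, C. Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).

\bibitem[Ga]{Ga} T. Gauthier, \emph{Strong bifurcation loci of full Hausdorff dimension}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

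\bibitem[GTV]{GTV} T. Gauthier, J. Taflin, G. Vigny, \emph{Sparsity of postcritically finite maps of $\P^k$ and beyond: a complex analytic approach}, arXiv:2305.02246.

\bibitem[McM]{McM} C. T. McMullen, \emph{The Mandelbrot set is universal}, in The Mandelbrot Set, Theme and Variations, London Math. Soc. Lecture Note Ser. 274, 2000.

\bibitem[Sh]{Sh} M. Shishikura, \emph{The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets}, Ann. of Math. 147 (1998).

\bibitem[Ta]{Ta} J. Taflin, \emph{Blenders near polynomial product maps of $\C^2$}, J. Eur. Math. Soc. 23 (2021).

\bibitem[TL]{TL} Tan Lei, \emph{Hausdorff dimension of subsets of the parameter space for families of rational maps}, Nonlinearity 11 (1998).

\end{thebibliography}

\end{document}
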